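# Finite-time singularities of complete Ricci flows on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the maximal solution of $u_t=\Delta\log u$ on $\mathbb R^2$ becomes extinct, for every finite nonatomic initial measure. No symmetry, decay or curvature hypothesis is made. The blow-up limit is always the cigar soliton, so every complete Ricci flow on a surface that ends in finite time ends in a round point or a cigar. The blow-up rate is not universal. We find it exactly in terms of the initial measure, characterize all rates that occur, and show that King's rate $2T/(T-t)^2$ is the slowest one.

## 1. Introduction

The metric $g=u|dx|^2$ on $\mathbb R^2$ moves by Ricci flow exactly when
$$u_t=\Delta\log u. \tag{1.1}$$
Its scalar curvature is $R=-u_t/u$, and we write $R_{\max}(t)=\sup R(\cdot,t)$. Every nonzero finite nonatomic measure $\mu$ is the initial area measure of a unique complete solution, which vanishes at time $T=\mu(\mathbb R^2)/4\pi$ [TY3]. For $\mu=u_0\,dx$ this is the classical maximal solution [ERV].

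We write $A\sim B$ if $A/B\to1$, and $A\asymp B$ if $A/B$ is bounded above and below by positive constants.

### Previous results

King [Ki] formally predicted the extinction profile for radial, compactly supported data: a cigar soliton attached to a hyperbolic cusp. The rigorous results are as follows.

* Daskalopoulos and Hamilton [DH] proved $R_{\max}\asymp(T-t)^{-2}$ for solutions with cusp-like decay.
* Daskalopoulos and del Pino [DP] established King's picture for a class of radial data.
* Daskalopoulos and Sesum [DS2] established it, with $R_{\max}\sim2T(T-t)^{-2}$, for bounded compactly supported data.
* Hui [Hu] obtained the constant $2(T+\beta)$ for bounded data that are radial and decreasing outside a ball, satisfy $u_0\sim2\beta|x|^{-2}(\log|x|)^{-2}$, and obey further conditions including a lower curvature bound.

See [IMS] for a survey. To my knowledge these are the best results to date. All the profile theorems require an exactly radial initial tail and an asymptotically hyperbolic end. In higher dimensions, tail-dependent Type II rates are known for special classes of Ricci and Yamabe flows [WuH, CDK].

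### New results

**Theorem A.** *Let $g(t)$, $0<t<T<\infty$, be a complete Ricci flow on a connected surface $M$ that cannot be continued past $T$ as a smooth complete Ricci flow. Then either $M$ is $S^2$ or $\mathbb{RP}^2$ and shrinks to a round point, or $M=\mathbb R^2$ and the following hold.*

1. *The curvature is bounded on $M\times J$ for each compact $J\subset(0,T)$.*
2. *$\liminf_{t\to T}(T-t)^2R_{\max}(t)\ge2T$.*
3. *For every $x_0\in M$, the pointed flows $\big(M,\ R_{\max}(t)\,g(t+\hat t/R_{\max}(t)),\ x_0\big)$ converge smoothly as $t\to T$ to the cigar $4|dy|^2/(e^{\hat t}+|y|^2)$, based at its tip.*

The compact case is due to Hamilton and Chow. Even statement 1 can fail when the area is infinite [GT2].

The finer behaviour is governed by a one-dimensional problem that has no singularity. Let $\nu$ be the push-forward of $\mu/2\pi$ under $x\mapsto s=\log|x|$. Let $w(s,t)(ds^2+d\theta^2)$ be the complete Ricci flow on the cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ starting from $\nu\otimes d\theta$. Thus
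$$w_t=(\log w)_{ss}\quad(s\in\mathbb R,\ t>0),\qquad w(\cdot,0)=\nu .$$
Put $W=w(\cdot,T)$. We will see that $W$ is integrable at $+\infty$. For $t$ near $T$, define $\sigma(t)$ by
$$\int_{\sigma(t)}^\infty W\,ds=2(T-t).$$

**Theorem B.** *For every nonzero finite nonatomic $\mu$, the following hold as $t\to T$.*

1. *(Exact rate.) $R_{\max}(t)\sim4/W(\sigma(t))$, and $-\log u(0,t)=2\sigma(t)+o(R_{\max}^{1/2})$.*
2. *(Global profile.) Uniformly in $x\in\mathbb R^2$,*
$$\frac1{u(x,t)}\sim\frac1{u(0,t)}+\frac{|x|^2}{W(\log^+|x|)}.$$
3. *(Convexity.) Uniformly in $x$, $\ \frac12W(-\frac12\log u)\,D^2(1/u)\to I$. In particular $1/u$ is eventually strictly convex.*
4. *(Tip.) With $r(t)=2\big(u(0,t)R_{\max}(t)\big)^{-1/2}$,*
$$R_{\max}\,r^2\,u\big(ry,\ t+\hat t/R_{\max}\big)\to\frac4{e^{\hat t}+|y|^2}\quad\text{in }C^\infty_{\rm loc}(\mathbb R^2\times\mathbb R).$$
5. *(Neck.) For $|x|\ge2r$ we have $|R|\le C+CR_{\max}/\log^2(|x|/r)$. If $t_k\to T$ and $|x_k|/r(t_k)\to\infty$, then $(\mathbb R^2,\ g(t_k)/W(\log|x_k|),\ x_k)$ converges smoothly to the flat cylinder of circumference $2\pi$.*

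In particular, the rate depends only on the radial distribution of $\mu$. Up to an absolute constant it can be read off directly. For $0<\tau<T$ let
$$L(\tau)=\inf\{s:\ \mu(|x|>e^s)\le4\pi\tau\},$$
with $L=+\infty$ for $\tau\le0$ and $L=-\infty$ for $\tau\ge T$. Set
$$\delta(\tau)=\sup\{d>0:\ d\,(L(\tau-d)-L(\tau+d))\le T\}.$$

**Theorem C.** *There is an absolute constant $C$ such that, for every $\mu$ and all $t$ sufficiently close to $T$,*
$$C^{-1}\le\frac{\delta(T-t)^2}{T}\,R_{\max}(t)\le C .$$
*A positive function $Q$ satisfies $Q(\tau)\asymp R_{\max}(T-\tau)$ near $\tau=0$ for some $\mu$ if and only if $Q^{-1/2}\asymp k$ for a Lipschitz function $k$ with $k(0)=0$.*

**Theorem D.** *Let $b(s)=s\,\mu(|x|>e^s)/4\pi$.*

1. *$R_{\max}=O((T-t)^{-2})$ as $t\to T$ if and only if $b$ is bounded as $s\to\infty$.*
2. *For $\beta\in[0,\infty)$, $(T-t)^2R_{\max}\to2(T+\beta)$ if and only if $b(s)\to\beta$.*
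3. *Suppose $d\nu=h(s)^{-2}ds$ for large $s$, where $h>0$ is smooth, $h'\to0$ and $hh''\to0$. Then $R_{\max}(t)\sim4h(L(T-t))^2$.*

For example, if $u_0=|x|^{-2}(\log|x|)^{-1-\alpha}$ near infinity, with $0<\alpha<1$, then
$$R_{\max}\sim4\,\big(2\alpha(T-t)\big)^{-1-1/\alpha}.$$
So the upper bound of [DH] fails for general finite-area data, even smooth complete data of bounded curvature.

### Method

Section 3 shows that at each time $t<T$ the end of the surface is asymptotic to $w$. Section 4 carries this information from spatial infinity to the singularity. The key observation is that $\xi=-\frac12\log u$ solves the heat equation of the flow and tends to infinity in both regimes, so functions of $\xi$ can serve as barriers.

We apply these barriers to two quantities of Hamilton [Ha], the first of which was used on $\mathbb R^2$ by L.-F. Wu [WuL]. We do not use reflection, differential Harnack inequalities, or the classification of eternal solutions [DS1].

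## 2. Quoted results

**(Q1)** [TY3, Theorem 1.1] Every nonzero nonatomic Radon measure on the plane or the cylinder is the weak initial value of a unique smooth complete conformal Ricci flow. Its lifespan is $1/4\pi$ times the mass of the lift of the measure to the universal cover. On the plane, if $T<\infty$, the area at time $t$ is $4\pi(T-t)$.

In particular $w$ exists for all $t>0$, and is independent of $\theta$ by uniqueness.

**(Q2)** [Che] A complete Ricci flow on a surface satisfies $R\ge-1/t$. Equivalently, its conformal factor divided by $t$ is nonincreasing in $t$.

**(Q3)** [TY1; TY2, Theorem 2.1] If $V$ is a smooth positive solution of (1.1) on $B_{2r}\times[0,t]$ and $\int_{B_{2r}}V(\cdot,0)\le2\pi t$, then $V(\cdot,t)\le C_0t/r^2$ on $B_r$. The constant $C_0$ is absolute.

**(Q4)** (Interior regularity [LSU], rescaled.) If $V$ solves (1.1) and $A^{-1}\le\rho^2V\le A$ on $B_d(z)\times[t-cd^2/\rho^2,t]$, then
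$$|\nabla^k\partial_t^j\log V|(z,t)\le C(A,c,j,k)\,d^{-k}(\rho/d)^{2j}\qquad(j+k\ge1).$$

**(Q5)** [GT1, To1; see To2, Theorem 3.2] Every smooth connected Riemannian surface has a unique instantaneously complete Ricci flow. Its maximal time is finite only on $S^2$, on $\mathbb{RP}^2$, and on conformal planes of finite area. In the compact cases it shrinks to a round point [Ha, Cho].

**(Q6)** [Ko, Theorem 1] Two complete Ricci flows of bounded curvature on a compact time interval that agree at the final time agree throughout. This is needed only for the "only if" part of Theorem D(2).

Replacing $u$ by $u(x,Tt)/T$, **we assume from now on that $T=1$.** Then $\nu(\mathbb R)=2$.

## 3. The end of the surface

Write $x=e^{s+i\theta}$ and $v=|x|^2u$, so that $v$ solves (1.1) on the cylinder. A bar denotes the mean over $\theta$. Put $n(s)=\nu((s,\infty))$ and
$$\rho(s)=\sup\{r>0:\ r\,\nu((s-r,s+r))\le1\}.$$
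This is an analogue of the critical radius used for Schrödinger operators [Sh]. Directly from the definition, $\rho$ is finite and $1$-Lipschitz, $\rho\ge\frac12$, and $\rho(s)\to\infty$ as $s\to\infty$. Moreover
$$\rho\,\nu((s-\rho,s+\rho))\le1\le\rho\,\nu([s-\rho,s+\rho]). \tag{3.1}$$

Let $(V,T')$ be either $(v,1)$ or $(w,2)$, and put $\ell=\log V$. In both cases $\bar V(\cdot,t)\,ds\to\nu$ vaguely as $t\to0$.

Choose a smooth $\varphi(s,t)$ with $\varphi_{ss}=\bar V$ and $\varphi_t=\bar\ell$. By (Q2), $\log t-C\le\bar\ell\le\bar V$ for small $t$, locally in $s$. Hence $\varphi(\cdot,t)$ converges in $L^1_{\rm loc}$ as $t\to0$. By convexity it converges locally uniformly, to a function $\varphi_0$ with $\varphi_0''=\nu$. Set
$$\psi=\varphi-\varphi_0=\int_0^t\bar\ell\,dt',\qquad m(s,t)=\int_s^\infty\bar V\,ds' .$$
Then, using (Q2) for the inequality,
$$\psi_{ss}=\bar V-\nu,\qquad \psi\ge t\bar\ell-t. \tag{3.2}$$

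**Proposition 3.1.**

(a) *For each $t\in(0,T')$, $m$ is finite, $\bar\ell_s\to0$ as $s\to\infty$, and $\psi_s=n-m$ a.e.*

(b) *For each $t\in(0,T')$ and all sufficiently large $s$, we have $|\psi+2t\log\rho|\le Ct(1+|\log t|)$, with $C$ absolute.*

(c) *Let $J\subset(0,T')$ be a compact interval. There is $s_J$ such that, for $s\ge s_J$ and $t\in J$,*
$$C^{-1}\le\rho^2V\le C,\qquad|\nabla^k\partial_t^j\ell|\le C_{jk}\,\rho^{-k}\quad(j+k\ge1).$$
*The constants $C$ and $C_{jk}$ depend on $J$ but not on $\mu$.*

*Proof.* **Step 1: upper bound for $\psi$.** Fix $(s_0,t_0)$. Put $\rho_0=\rho(s_0)$ and $y=(s-s_0)/\rho_0$. Subtract from $\varphi$ a supporting line of $\varphi_0$ at $s_0$. By (3.1), we then have $0\le\varphi_0\le|y|$ for $|y|\le1$. Jensen's inequality gives $\varphi_t\le\log\varphi_{ss}$.

For $|y|<1$ and $0\le t\le t_0$, define
$$\Theta=t_0+\frac{y^2}{t_0}+t\log\frac{40}{t_0\rho_0^2(1-y^2)^2}.$$
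Since $t_0<2$,
$$\Theta_{ss}\le\frac{2/t_0+8t_0}{\rho_0^2(1-y^2)^2}<e^{\Theta_t}.$$
Also $\Theta>\varphi$ for small $t$, and $\Theta\to\infty$ as $|y|\to1$ for $t>0$. So $\varphi$ cannot touch $\Theta$ at a first time. Evaluating at $(s_0,t_0)$, which was arbitrary, gives
$$\psi(s,t)\le t\log\frac{40e}{t\rho(s)^2}. \tag{3.3}$$

**Step 2: proof of (a).** If $m$ were infinite, (3.2) would give $\psi_s\to+\infty$, contradicting (3.3). Since $\bar\ell_{ss}\le\bar V/t$, the limit $\kappa=\lim_{s\to\infty}\bar\ell_s\in[-\infty,\infty)$ exists. We have $\kappa\le0$ because $e^{\bar\ell}\le\bar V$.

For $V=w$, completeness excludes $\kappa<0$. For $V=v$, take $t<t'<1$. The area law gives
$$\partial_s\int_t^{t'}\bar\ell=2(t'-t)+\frac1{2\pi}\int_{|x|<e^s}\big(u(x,t')-u(x,t)\big)\,dx\longrightarrow0 .$$
By (Q2), $\int_t^{t'}\bar\ell\le(t'-t)\big(\bar\ell(s,t)+\log(t'/t)\big)$. Thus $\bar\ell(s,t)\ge-o(s)$, and again $\kappa=0$.

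Now (3.2) and (3.3) give $\psi=o(s)$. So the limit of $\psi_s$ is $0$, and $\psi_s=n-m$.

**Step 3: upper bound for $V$.** Let $J=[t_1,t_2]$ and $r=t_1\rho(s)/8$. Lift $V$ to the universal cover, and consider the disc of radius $2r$ about $(s,\theta)$. By (3.1), the upper limit as $\varepsilon\to0$ of its area at time $\varepsilon$ is at most $(4r+2\pi)/\rho(s)$. This is less than $t_1$ for large $s$. Applying (Q3) from a small time $\varepsilon$ gives $V\le C\rho^{-2}$ for $t\in J$.

**Step 4: a reverse Jensen inequality.** This step uses the argument of Brezis and Merle [BM]. Fix $t$. The function $V/t-\Delta\ell$ is nonnegative, and by Step 2 it is integrable on $\{s>0\}$. So we can choose $s_1$ such that $f=\mathbf 1_{s>s_1}\Delta\ell$ has $\|f\|_{L^1}\le1$. Let
$$G=\frac1{2\pi}\log|1-e^{-|s|+i\theta}|,\qquad N=G*f .$$
The Fourier series of $G$ shows that $\Delta N=f-\bar f$ and $\bar N=0$. Since $|\sin(\theta/2)|\le|1-e^{-|s|+i\theta}|\le2$, Jensen's inequality gives
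$$\overline{e^{|N|}}\le\sup_s\overline{e^{|G|}}\le C .$$

The function $E=\ell-\bar\ell-N$ is harmonic on $\{s>s_1\}$, and $\bar E=0$. For large $s$ we have $\ell\le0$ by Step 3, so $\overline{|E|}\le2|\bar\ell|+C=o(s)$. Therefore $E$ has no growing Fourier modes, and $E\to0$ uniformly as $s\to\infty$.

Hence $\bar V\le Ce^{\bar\ell}$ for large $s$. By (3.2), there are an absolute constant $C_1$ and a number $s_2=s_2(t)$ with
$$\psi_{ss}+\nu\le C_1e^{\psi/t}\quad\text{on }[s_2,\infty). \tag{3.4}$$

**Step 5: lower bound for $\psi$.** We compare with an elliptic subsolution, in the spirit of [GZ]. Fix $t$, let $s_0$ be large, and put $\rho_0=\rho(s_0)$. By (3.1) there is a measure $\nu'\le\nu$ of mass $t/(2\rho_0)$ supported in $[s_0-\rho_0,s_0+\rho_0]$. Put
$$U(s)=\frac12\int|s-s'|\,d\nu'(s'),\qquad y=\frac{s-s_0}{4\pi\rho_0}.$$
Then $U''=\nu'$ and $\big|U-\pi t|y|\big|\le t/4$. Define
$$\underline\psi=2ty\arctan y-U+t\log\frac{ct}{\rho_0^2(1+y^2)} .$$
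We have
$$\underline\psi''+\nu'=\frac{t}{8\pi^2\rho_0^2(1+y^2)},\qquad e^{\underline\psi/t}\le\frac{e^{1/4}ct}{\rho_0^2(1+y^2)} .$$
So $\underline\psi''+\nu\ge C_1e^{\underline\psi/t}$ for a small absolute constant $c$.

By (3.4), $\underline\psi-\psi$ is convex on each interval in $[s_2,\infty)$ where it is positive. Thus $(\underline\psi-\psi)_+$ is convex on $[s_2,\infty)$. It is $o(s)$, hence nonincreasing, and it vanishes at $s_2$ once $\rho_0$ is large. It therefore vanishes identically, and
$$\psi(s_0,t)\ge t\log(ct/\rho_0^2)-t/4 .$$
Together with (3.3), this proves (b).

**Step 6: proof of (c).** Let $t_3=(t_2+T')/2$. By (Q2),
$$\psi(s,t_3)-\psi(s,t_2)\le(t_3-t_2)\big(\bar\ell(s,t_2)+\log(t_3/t_2)\big).$$
So (b) gives $\bar\ell(s,t_2)\ge-2\log\rho-C$ for large $s$.

Take $s_0$ large, and consider $Z=C'-2\log\rho(s_0)-\ell(\cdot,t_2)$ on $\{|s-s_0|\le1\}$. By Step 3 and (Q2), for suitable $C'$ we have $Z\ge0$ and $\Delta Z\ge-1$. We have just shown that $\bar Z\le C$. The mean value inequality on unit discs gives $Z(s_0,\theta)\le C$.

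This is the lower bound for $V$ at time $t_2$, and (Q2) extends it to $J$. For the derivative bounds, apply the two-sided bound on $[t_1/2,t_2]$ and use (Q4) on the universal cover with $d=\rho/2$. ∎

Superscripts $v$ and $w$ will distinguish the two cases.

**Lemma 3.2.** *Let $0<t_2\le1$. Let $D(s,t)$ be smooth for large $s$ and $0<t\le t_2$, and put $\tilde w=w+D_{ss}$. Assume:*

(i) *$\limsup_{s\to\infty}|D(s,t)|\to0$ as $t\to0$.*

(ii) *As $s\to\infty$, locally uniformly in $t\in(0,t_2]$,*
$$\tilde w\asymp\rho^{-2},\qquad D_t=\log(\tilde w/w)+o(1),\qquad D_{tt}=O(1).$$

*Then $\tilde w/w\to1$ and $\rho D_s\to0$ as $s\to\infty$, for each $t\in(0,t_2]$.*

*Proof.* Given $\varepsilon>0$, choose $t_1$ small and then $s_1>0$ large. We can arrange that $|D(s,t_1)|\le\varepsilon$ for $s\ge s_1$, and that
$$|D_t-\alpha D_{ss}|\le\varepsilon\quad\text{on }[s_1,\infty)\times[t_1,t_2],\qquad\text{where }\ 0<\alpha=\int_0^1\frac{d\lambda}{w+\lambda D_{ss}}\le Cs^2 .$$
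On this region $D$ is bounded, because $D_t$ is. For $A,K$ large and every $\eta>0$, the maximum principle gives
$$|D|\le\varepsilon(1+t)+Ae^{Kt}/s+\eta s .$$
Let $\eta\to0$, then $s\to\infty$, then $\varepsilon\to0$. This shows that $D\to0$, locally uniformly in $t\in(0,t_2]$. Interpolating with $D_{tt}=O(1)$ and $D_{ss}=O(\rho^{-2})$ gives $D_t\to0$ and $\rho D_s\to0$. ∎

Take $D=\psi^v-\psi^w$, so that $\tilde w=\bar v$. Proposition 3.1(b) gives (i). Proposition 3.1(c) gives (ii), since the angular oscillation of $\log v$ is $O(1/\rho)$. Hence, for each $t\in(0,1)$,
$$v/w\to1,\qquad m^v-m^w=o(1/\rho)\qquad(s\to\infty). \tag{3.5}$$

## 4. From spatial infinity to the extinction time

In this section $t\in[\frac12,1)$. Constants may depend on $\mu$.

### Evolution equations

With $z=x_1+ix_2$, set
$$p=\frac1u,\qquad\xi=\frac12\log p,\qquad H=\Delta p,\qquad q=4p_{zz},\qquad\Gamma=p|\nabla\xi|^2=|\nabla\sqrt p|^2,$$
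and let $\Box=\partial_t-p\Delta$. The eigenvalues of $D^2p$ are $(H\pm|q|)/2$. Equation (1.1) becomes $p_t=p\Delta p-|\nabla p|^2$, and $R=H-4\Gamma\ge-2$. Differentiating gives
$$\Box\xi=0,\qquad\Box H=-|q|^2,\qquad\Box q=2i(p_{x_1}q_{x_2}-p_{x_2}q_{x_1})-Hq .$$
Consequently, for any smooth function $\chi$,
$$\Box\chi(\xi)=-\chi''(\xi)\,\Gamma, \tag{4.1}$$
and
$$\Box|q|^2\le4|q||\nabla p||\nabla q|-2p|\nabla q|^2-2H|q|^2\le-2R|q|^2\le4|q|^2. \tag{4.2}$$
In terms of the Ricci potential $f=2\xi$, these are Hamilton's quantities: $H=R+|\nabla f|_g^2$, and $|q|$ is a constant multiple of the norm of the trace-free Hessian of $f$.

### The profile functions

By (Q2) and Proposition 3.1, $u\le2\sup u(\cdot,\frac12)<\infty$. So $\xi\ge\xi_0$ for some constant $\xi_0\le0$. Put
$$\Phi=4/W,\qquad\Psi(s)=\int_s^\infty W .$$
By Proposition 3.1(c) for $w$, on $[\xi_0,\infty)$ we have
$$\Phi\asymp\rho^2,\qquad|\Phi'|\le C\Phi^{1/2},\qquad|\Phi''|\le C . \tag{4.3}$$
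In particular $\Phi^{1/2}$ is Lipschitz and $\Phi\to\infty$. Since $\Psi'=-4/\Phi$, as $s\to\infty$ we have the implications
$$\Psi(s')-\Psi(s)=o(\Phi(s)^{-1/2})\ \Longrightarrow\ s'-s=o(\Phi(s)^{1/2})\ \Longrightarrow\ \Phi(s')\sim\Phi(s). \tag{4.4}$$

Now $p=|x|^2/v$. By Proposition 3.1(c), as $|x|\to\infty$ and locally uniformly in $t<1$,
$$D^2p=\frac2vI+O(\rho),\qquad\xi=s+O(\log\rho),\qquad\Phi(\xi)\sim\Phi(s). \tag{4.5}$$
Also $|\log(w/W)|\le C(1-t)$ for large $s$. With (3.5), this gives
$$\limsup_{|x|\to\infty}\Big|\frac H{\Phi(\xi)}-1\Big|\le C(1-t), \tag{4.6}$$
where $C$ is independent of $t$.

### A caloric function that measures area

Identify $\mathbb R^2$ with $\mathbb C$, and define
$$F(x,t)=\frac1{2\pi}\int\operatorname{Re}\frac y{y-x}\;u(y,t)\,dy=2(1-t)-\frac1{2\pi}\int\frac{x\cdot(x-y)}{|x-y|^2}\,u(y,t)\,dy .$$

**Lemma 4.1.** *We have $F(0,t)=2(1-t)$ and $\Box F=0$, and $F$ is bounded on compact time intervals. With $C$ independent of $t$,*
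$$\limsup_{|x|\to\infty}\ \Phi(\xi)^{1/2}\,|F-\Psi(\xi)|\le C(1-t). \tag{4.7}$$

*Proof.* The first kernel differs from $\mathbf 1_{|y|>|x|}$ by at most $\min(|x|,|y|)/|x-y|$. On the cylinder this bound is an integrable convolution kernel with exponential decay. For fixed $t$ and all $s'\in\mathbb R$,
$$v(s',\theta',t)\le C\rho(s')^{-2}\le C(1+2|s-s'|)^2\rho(s)^{-2}.$$
Hence $F=m^v+O(\rho^{-2})$. Furthermore,
$$m^w(s,t)-\Psi(s)=\int_t^1(\log w)_s\,dt'=O\big((1-t)/\rho\big)$$
uniformly in $t$, and $\Psi(\xi)-\Psi(s)=O(\rho^{-2}\log\rho)$ by (4.5). Together with (3.5), these estimates prove (4.7).

The second formula for $F$ gives $\Delta F=-(2u+x\cdot\nabla u)$. By (1.1), the function
$$F(x,\tfrac12)-\int_{1/2}^t(2+x\cdot\nabla\log u)\,dt'$$
has the same Laplacian as $F(\cdot,t)$. Both tend to zero at infinity, since $2+x\cdot\nabla\log u=\partial_s\log v=O(1/\rho)$. So they are equal. This gives the boundedness and $F_t=p\Delta F$. ∎

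### The main estimate

We use the following maximum principle on $\mathbb R^2\times[t_0,t_1]$, where $t_1<1$. Let $\omega=\log(e+|x|^2)$.

*If $Z\le C\omega^2$, $\ \Box Z\le CZ$ and $Z(\cdot,t_0)\le0$, then $Z\le0$.*

Indeed, $p\le C(1+|x|^2)\omega^2$ on this region, so $p\Delta\omega^3\le C\omega^3$. The usual argument therefore applies to $Z-\varepsilon e^{Kt}\omega^3$ with $K$ large. All the functions below satisfy the growth condition, by (4.5) and Lemma 4.1.

**Proposition 4.2.** *As $t\to1$ we have $\inf_x\xi\to\infty$ and, uniformly in $x$,*
$$D^2p=\tfrac12\Phi(\xi)\,(I+o(1)),\qquad F=\Psi(\xi)+o(\Phi(\xi)^{-1/2}). \tag{4.8}$$

*Proof.* **Step 1: a rough bound.** Let $|\Phi''|\le C_*$ on $[\xi_0,\infty)$. By (4.6), we can choose $t_0<1$ and then $A>0$ such that $e^{C_*(1-t_0)}\le2$ and $H+2\le2\Phi(\xi)+A$ at time $t_0$. Put
$$B=e^{C_*(t-t_0)}\big(2\Phi(\xi)+A\big).$$
Since $4\Gamma\le H+2$, (4.1) gives $\Box B\ge C_*B-C_*(H+2)$. So $Z=H+2-B$ satisfies $\Box Z\le C_*Z$, and hence $Z\le0$ on $[t_0,1)$. Using (4.5) on $[\frac12,t_0]$, we conclude that
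$$|H|+\Gamma+|R|\le C\Phi(\xi)\quad\text{on }\mathbb R^2\times[\tfrac12,1). \tag{4.9}$$

In particular $|\nabla\sqrt p|$ is bounded on each sublevel set of $p$, uniformly in $t$. So if $p(x,t)\le P$, then $p(\cdot,t)\le4P$ on a disc about $x$ whose radius is independent of $x$ and $t$. Since $\int u\,dx\to0$, it follows that $\inf_x\xi\to\infty$.

**Step 2: weights.** Let $\chi_0(\xi)=(1+\xi-\xi_0)^{-2}$. By (4.3), each $\chi\in\{\Phi,\Phi^{-1/2},\chi_0\}$ satisfies $|\chi''|\Phi\le C\chi$. By (4.1) and (4.9), there is $K$ such that
$$|\Box\chi(\xi)|\le K\chi(\xi)$$
for all three weights. At $t=\frac12$ we have $|q|^2\le C\Phi(\xi)$ by (4.5). Comparing with a multiple of $e^{(K+4)t}\Phi(\xi)$ and using (4.2) gives
$$|q|^2\le C\Phi(\xi)\quad\text{on }\mathbb R^2\times[\tfrac12,1). \tag{4.10}$$

**Step 3: sharp bounds.** Let $(Y,\chi)$ be either $(H-\Phi(\xi),\ \Phi)$ or $(F-\Psi(\xi),\ \Phi^{-1/2})$. By (4.1), (4.9), (4.10) and $|\Psi''|\le C\Phi^{-3/2}$, in both cases $|\Box Y|\le C\chi(\xi)$.

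Fix any $t_0\in[\frac12,1)$. By (4.6) or (4.7), there is $A=A(t_0)$ such that
$$|Y|\le C(1-t_0)\chi(\xi)+A\chi_0(\xi)\quad\text{at time }t_0,$$
with $C$ independent of $t_0$. The maximum principle gives, for $t_0\le t<1$,
$$|Y|\le e^{K(t-t_0)}\Big[\big(C(1-t_0)+C(t-t_0)\big)\chi(\xi)+A\chi_0(\xi)\Big].$$
Now $\chi_0/\chi\to0$ at infinity, and $\inf_x\xi\to\infty$. Hence
$$\limsup_{t\to1}\ \sup_x\frac{|Y|}{\chi(\xi)}\le C(1-t_0).$$
Let $t_0\to1$. Together with (4.10), this proves (4.8). ∎

At $x=0$ we have $F=2(1-t)=\Psi(\sigma(t))$. So (4.8) and (4.4) give
$$\xi(0,t)=\sigma(t)+o\big(\Phi(\sigma(t))^{1/2}\big). \tag{4.11}$$

## 5. Proofs of Theorems B and A

Theorem B(3) is the first part of (4.8).

### The tip

For $t$ near $1$, the function $p(\cdot,t)$ is proper and has positive definite Hessian. So it has a unique minimum point $X(t)$, which depends smoothly on $t$. Put
$$a=p(X(t),t),\qquad\Lambda=\Phi(\tfrac12\log a),\qquad r=2\sqrt{a/\Lambda}.$$
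All three tend to infinity. We will show that $a\sim1/u(0,t)$ and $\Lambda\sim R_{\max}$, so this $r$ is asymptotic to the one in Theorem B.

Since $a'=aH(X,t)$, (4.8) and (4.3) give
$$a'/a\sim\Lambda,\qquad|\Lambda'|\le C\Lambda^{3/2},\qquad r'/r\sim\Lambda/2 . \tag{5.1}$$
In particular $\Lambda^{-1/2}\le C(1-t)$, so $(1-t)\Lambda\to\infty$. The functions
$$\hat p(y,\hat t)=a^{-1}p(X+ry,\ t+\hat t/\Lambda),$$
with $a,X,r,\Lambda$ evaluated at $t$, are therefore defined on time intervals that exhaust $\mathbb R$ as $t\to1$. They solve
$$4\hat p_{\hat t}=\hat p\Delta\hat p-|\nabla\hat p|^2.$$
By (5.1), $\min_y\hat p(y,\hat t)\to e^{\hat t}$ locally uniformly.

By (4.3), $(\Phi(\xi)/\Lambda)^{1/2}=1+O(\Lambda^{-1/2}|\log\hat p|)$. So (4.9) gives
$$|\partial_{\hat t}\log\hat p|+|\nabla_y\sqrt{\hat p}|\le C\quad\text{wherever }|\log\hat p|\le\Lambda^{1/2}.$$
Since $\hat p(0,0)=1$, a continuity argument bounds $\hat p$ above on compact sets. Consequently $\Phi(\xi)/\Lambda\to1$ on compact sets.

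By (Q4), every sequence $t\to1$ has a subsequence along which $\hat p$ converges smoothly. By (4.8) the limit has Hessian $2I$, so it equals $e^{\hat t}+|y-y_0(\hat t)|^2$. The equation forces $y_0'=0$, and $y_0(0)=0$. Hence, without passing to subsequences,
$$\hat p\to e^{\hat t}+|y|^2\quad\text{in }C^\infty_{\rm loc}. \tag{5.2}$$

Differentiating $\nabla p(X(t),t)=0$ gives $D^2p\,X'=-a\nabla H$. By (5.2), $\nabla H(X,t)=o(\Lambda/r)$. Therefore $|X'|=o(a/r)=o(r')$, and integrating gives $|X|=o(r)$.

So (5.2) remains true with $X$ replaced by any fixed point. In particular $p(0,t)\sim a$. By (4.11) and (4.4),
$$\Lambda\sim\Phi(\sigma(t))=4/W(\sigma(t)). \tag{5.3}$$
Since $\log r=\frac12\log a+O(\log\Lambda)$, we also have $\Phi(\log r)\sim\Lambda$.

### The global profile

Let a dot denote differentiation along a unit-speed ray from $X$. Along the ray $\dot p>0$, and $\Phi'(\xi)/\Phi(\xi)=o(1)$ uniformly. By (4.8),
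$$(\dot p^2)^{\displaystyle\cdot}=(1+o(1))\,\Phi(\xi)\,\dot p=(1+o(1))\big((p-a)\Phi(\xi)\big)^{\displaystyle\cdot}.$$
Thus $\dot p^2\sim(p-a)\Phi(\xi)$. It follows that the derivative of $\sqrt{(p-a)/\Phi(\xi)}$ along the ray is $\frac12+o(1)$. Integrating again, we get, uniformly in $x$,
$$p-a=\big(\tfrac14+o(1)\big)\,\Phi(\xi)\,|x-X|^2 . \tag{5.4}$$

It suffices to check Theorem B(2) along sequences $(x,t)$ of two kinds.

* Suppose $|x|=o(r)$. Then $p\sim a$ by (5.2). Since $\Phi^{1/2}$ is Lipschitz,
$$|x|^2\Phi(\log^+|x|)\le C|x|^2\big(\Lambda+\log^2(r/|x|)\big)=o(a).$$
* Suppose $|x|\ge cr$ for some $c>0$. Then $|x-X|\sim|x|$. Also $p-a\asymp p$, by (5.2) and monotonicity along rays. So (5.4) gives $\log|x|=\xi+O(\log\Phi(\xi))$. By (4.4), $\Phi(\xi)\sim\Phi(\log|x|)$.

In both cases $p\sim a+\frac14|x|^2\Phi(\log^+|x|)$. This is Theorem B(2).

### The neck and the maximum curvature

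Let $\lambda=s-\log r>0$. Then
$$ae^{-2s}=\tfrac14\Lambda e^{-2\lambda}\le C(1+\lambda)^2e^{-2\lambda}\,\Phi(s).$$
By Theorem B(2), $v(\cdot,t)\ge c\rho^{-2}$ on $\{s>\log r\}$. Moreover $v/W\to1$ when $t\to1$ and $\lambda\to\infty$.

For $t'\in[\frac12,t]$, (Q2) gives $\frac12v(\cdot,t)\le v(\cdot,t')\le2v(\cdot,\frac12)$. Hence $v\asymp\rho^{-2}$ on $\{s>\log r(t)\}\times[\frac12,t]$, with constants independent of $t$.

Apply (Q4) with $d=\min(\lambda,\rho(s)/2)$, and use $\rho(s)\le C\Lambda^{1/2}+\lambda$. This gives
$$|R|\le C+C\Lambda/\lambda^2,\qquad|\nabla^k\log v|\le C_kd^{-k}. \tag{5.5}$$
On $\{|x|\le Nr\}$, for any fixed $N$, (5.2) gives $R/\Lambda=(1+|x|^2/r^2)^{-1}+o(1)$. Outside this set, (5.5) gives $|R|/\Lambda\le o(1)+C/\log^2N$. Hence $R_{\max}\sim\Lambda$.

Now (5.3) and (4.11) give Theorem B(1), and (5.2) gives B(4). Finally, (5.5) and $v/W\to1$ give B(5). This proves Theorem B. ∎

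### The sharp lower bound

We have $(\log W)''\le W$ by (Q2), and $(\log W)'\to0$ by Proposition 3.1(a). Integrating from infinity gives $-W'\le W\Psi=-(\Psi^2/2)'$. Integrating again gives
$$W\le\Psi^2/2 . \tag{5.6}$$
This is a one-dimensional form of the width estimate in [DH]. By Theorem B(1),
$$(1-t)^2R_{\max}(t)\sim\frac{\Psi^2}{W}(\sigma(t))\ge2 . \tag{5.7}$$
For general $T$ the lower bound is $2T$.

*Proof of Theorem A.* Restart the flow at a time $\varepsilon>0$. By (Q5), either we are in one of the compact cases, or $g(\varepsilon)$ is a conformal plane of area $4\pi(T-\varepsilon)$. In the second case apply Proposition 3.1(c), (5.7) and Theorem B(4) to its area measure. Since $\varepsilon$ is arbitrary, all three statements follow. ∎

## 6. Proofs of Theorems C and D

In this section $\psi=\psi^w(\cdot,1)$ and $\tau=1-t$. By Proposition 3.1, there is $s_*$ such that on $[s_*,\infty)$
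$$\psi'=n-\Psi,\qquad W\asymp e^\psi\asymp\rho^{-2}, \tag{6.1}$$
with **absolute** constants. Note that $L(\tau)=\inf\{s:n(s)\le2\tau\}$ and $\Psi(\sigma)=2\tau$.

### Proof of Theorem C

Put $\rho_0=\rho(\sigma)$. By Theorem B(1) and (6.1), it suffices to prove $\delta(\tau)\asymp1/\rho_0$ for small $\tau$, with absolute constants.

*Upper bound.* For small $\tau$, the interval $I=[\sigma-\rho_0/2,\sigma+\rho_0/2]$ lies in $[s_*,\infty)$. By (6.1), $\Psi=2\tau+O(1/\rho_0)$ on $I$, and the mean of $\psi'$ over $I$ is $O(1/\rho_0)$. By (3.1), the oscillation of $n$ on $I$ is at most $1/\rho_0$.

So $|n-2\tau|<2d$ on $I$, where $d=C/\rho_0$ and $C>1$ is absolute. Then $L(\tau-d)-L(\tau+d)\ge\rho_0$, and hence $\delta(\tau)\le d$.

*Lower bound.* Let $d=1/((2N+1)\rho_0)$, with $N$ to be chosen. Put
$$y(s)=\int_\sigma^s(2\tau-\Psi)\,ds'.$$
Then $y(\sigma)=y'(\sigma)=0$ and $y''=W$.

Suppose $n(\sigma+N\rho_0)\ge2(\tau-d)$. On $[\sigma,\sigma+N\rho_0]$ we then have $\psi'\ge y'-2d$, so $\psi\ge\psi(\sigma)+y-1$. By (6.1), $y''\ge c\rho_0^{-2}e^y$ there. Hence $y'^2\ge2c\rho_0^{-2}(e^y-1)$, which forces
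$$N\le\int_0^\infty\frac{dy}{\sqrt{2c(e^y-1)}}<\infty .$$
Fix an absolute $N$ larger than this integral. Then $n(\sigma+N\rho_0)<2(\tau-d)$, so $L(\tau-d)\le\sigma+N\rho_0$.

If $\sigma-N\rho_0\ge s_*$, the same argument to the left of $\sigma$ gives $n(\sigma-N\rho_0)>2(\tau+d)$. So $L(\tau+d)\ge\sigma-N\rho_0$. If instead $\sigma-N\rho_0<s_*$, then for small $\tau$
$$L(\tau+d)\ge L(\tfrac12)\ge s_*-\rho_0>\sigma-(N+1)\rho_0 .$$
In both cases $d\,(L(\tau-d)-L(\tau+d))\le1$. Hence $\delta(\tau)\ge d$.

*The possible rates.* By its definition, $\delta$ is $1$-Lipschitz and $\delta(\tau)\le\tau$. This proves necessity.

Conversely, after scaling and extending $k$, we may assume that it is $1$-Lipschitz on $[0,1]$ and positive on $(0,1]$. Take the radial measure $\mu$ of mass $4\pi$ with $L(\tau)=\int_\tau^1k^{-2}$. Writing $k=k(\tau)$, we have
$$\frac{2d^2}{k(k+d)}\le d\,\big(L(\tau-d)-L(\tau+d)\big)\le\frac{2d^2}{k(k-d)},$$
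where the upper bound is for $d<k$. Hence $k/2\le\delta\le k$. ∎

### Proof of Theorem D

Note that $b(s)=s\,n(s)/2$, and that $\sigma(t)$ takes all large values as $t\to1$.

**(1)** If $n=O(1/s)$, then $\rho\asymp s$. So $W\asymp s^{-2}$, and the quantity in (5.7) is bounded.

Conversely, suppose it is bounded. Then $(1/\Psi)'=W/\Psi^2\ge c$, so $\Psi=O(1/s)$. By (5.6), $W=O(s^{-2})$, so $\rho\ge cs$. Summing (3.1) over intervals in geometric progression gives $n=O(1/s)$.

**(2)** Suppose $s\,n(s)\to2\beta$. Then $\rho\asymp s$. Choose $\eta\in C_c^\infty((1,2))$ with $\int\eta=1$, and put
$$\gamma(s)=\int_1^s\Big(\frac{2\beta}{s'}-n(s')\Big)ds',\qquad\gamma^\sharp(s)=\int\gamma(\lambda s)\,\eta(\lambda)\,d\lambda .$$
Since $s\gamma'\to0$, we have $\gamma^\sharp-\gamma\to0$ and
$$s^2(\gamma^\sharp)''=\int\big(\gamma(\lambda s)-\gamma(s)\big)(\lambda^2\eta)''\,d\lambda\to0 .$$
Define
$$D=\int_0^t\log\frac{2(t'+\beta)}{s^2}\,dt'+\gamma^\sharp-\gamma-\psi^w .$$
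Because $\gamma''=\nu-2\beta/s^2$, the function $D$ is smooth, and
$$w+D_{ss}=\frac{2(t+\beta)}{s^2}+(\gamma^\sharp)''.$$
By Proposition 3.1, the hypotheses of Lemma 3.2 hold with $t_2=1$. So $W\sim2(1+\beta)/s^2$, and the quantity in (5.7) tends to $2(1+\beta)$.

Conversely, suppose it tends to $2(1+\beta)$. Then $(1/\Psi)'\to1/(2+2\beta)$. Hence $s\Psi$ and $s^2W$ both tend to $2(1+\beta)$, and $\rho\asymp s$.

By Proposition 3.1(c), the solutions $\lambda^2w(\lambda s,t)$ subconverge smoothly on $(0,\infty)\times(0,2)$ as $\lambda\to\infty$. On compact time intervals, each limit is comparable to $s^{-2}$ and defines a complete Ricci flow of bounded curvature on $(0,\infty)\times S^1$. At $t=1$ it equals $2(1+\beta)/s^2$. By (Q6) it equals $2(t+\beta)/s^2$ for all $t\in(0,1]$.

Thus $s^2w(s,t)\to2(t+\beta)$, locally uniformly in $t\in(0,1]$. Using Proposition 3.1(b) to control small times, we conclude that $\psi(s)+2\log s$ has a finite limit. By (6.1), for every $\lambda>1$,
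$$\int_s^{\lambda s}n=\int_s^{\lambda s}\Psi+\psi(\lambda s)-\psi(s)\longrightarrow2\beta\log\lambda .$$
Since $n$ is monotone, letting $\lambda\to1$ gives $s\,n(s)\to2\beta$.

**(3)** Since $h'\to0$, we have $\rho\asymp h$. Take $D=-2t\log h-\psi^w$. Then
$$w+D_{ss}=h^{-2}-2t(\log h)''\sim h^{-2},$$
and Lemma 3.2 applies with $t_2=1$. It gives $W\sim h^{-2}$ and $n-\Psi=\psi'=o(1/\rho)$.

Hence $\Psi(L(\tau))=\Psi(\sigma)+o\big(1/\rho(L(\tau))\big)$. By (4.4) and Theorem B(1),
$$R_{\max}\sim\Phi(\sigma)\sim\Phi(L(\tau))\sim4h(L(\tau))^2 .\qquad∎$$
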